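\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=14.5cm,textheight=22cm,centering]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\calS}{\mathcal S}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dA}{\,\mathrm{dA}}
\newcommand{\ds}{\,\mathrm{ds}}
\newcommand{\Lop}{\mathbf L}
\newcommand{\Top}{\mathbf T}
\newcommand{\Pol}{\mathrm{Pol}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Planar orthogonal polynomials for general droplets]
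{Planar orthogonal polynomials for general droplets: exponential accuracy and boundary universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hedenmalm and Wennman found an asymptotic expansion of the orthogonal polynomials $P_{m,n}$ for the planar measure $e^{-2mQ}\mathrm{dA}$ when $Q$ is real-analytic and the droplet is bounded by one smooth Jordan curve. We obtain an expansion for droplets with any number of smooth outer boundary curves. The $j$-th coefficient is $O(C^jj!)$, and optimal truncation leaves an error $O(e^{-cm})$ in a fixed neighborhood of the closed exterior of the droplet. Both bounds are sharp, and both are new already for one curve. For $C^\infty$ potentials the expansion holds to all orders. For real-analytic, strictly subharmonic potentials we find the leading term with no hypothesis on the droplet, and we show that the full expansion may then fail. Finally, we prove the boundary universality conjecture for random normal matrices in its full local form, for $C^2$ potentials.
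\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Orthogonal polynomials and exponentially varying weights}
Throughout, $Q:\C\to\R$ is a $C^2$-smooth potential, and the parameter $\tau$ satisfies
\begin{equation}\label{eq:growth}
0<\tau<\liminf_{z\to\infty}\frac{Q(z)}{\log|z|}.
\end{equation}
For large real $m$ and an integer $n=\tau m$, we denote by $P_{m,n}$ the orthonormal polynomial of degree $n$ in $L^2(\C,e^{-2mQ}\mathrm{dA})$ with positive leading coefficient.

The asymptotics of $P_{m,n}$ are governed by an obstacle problem. Let $\check Q_\tau$ be the largest subharmonic minorant of $Q$ which is at most $\tau\log|z|+O(1)$ at infinity. The set $\{\check Q_\tau=Q\}$ is the \emph{contact set}, and the support $\calS_\tau$ of $\Delta\check Q_\tau$ is the \emph{droplet}. We write $\Omega=\Omega_\tau$ for the component of $\widehat\C\setminus\calS_\tau$ which contains $\infty$, and call $\Gamma=\partial\Omega$ the \emph{outer boundary}.

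\subsection{Earlier asymptotic formulae}
Suppose that $Q$ is real-analytic and strictly subharmonic near the droplet, and that the contact set is the closure of a smooth Jordan domain. Under these assumptions Hedenmalm and Wennman \cite{HW} expanded $P_{m,n}$ in powers of $1/m$, with error $O(m^{-\kappa})$ for each $\kappa$, within distance $A(m^{-1}\log m)^{1/2}$ of $\Omega$. Hedenmalm \cite{H} later used a soft Riemann--Hilbert problem to reach the error $O(e^{-c\sqrt m})$ within distance $cm^{-1/4}$ of $\Omega$; see also \cite{HW2}. To our knowledge this is the best earlier result. For local expansions of Bergman kernels with analytic weights, by contrast, the error is known to be $O(e^{-cm})$ \cite{RSV}.

All three papers \cite{HW,H,HW2} need real-analyticity and a single outer boundary curve. Disconnected droplets have been treated for special potentials; see \cite{BY} and the discussion in \cite{AC}. Weighted Szeg\H{o} kernels appear in the work on spectral gaps and outposts in \cite{ACC,AJ}. For fixed measures on several curves, the model is the classical theory of Widom \cite{Wi}. Analyticity has recently been relaxed for fixed weights on a Jordan domain \cite{Hu}.

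\subsection{The boundary universality conjecture}
For integer $m$, the eigenvalues of the random normal matrix model form a determinantal process with kernel
\[
\mathrm K_m(z,w)=e^{-mQ(z)-mQ(w)}\sum_{j<m}P_{m,j}(z)\overline{P_{m,j}(w)}.
\]
Conjecture 1.4.1 of \cite{HW} predicts an error function scaling limit at every point near which $\partial\calS_1$ is smooth, for $C^2$ potentials with $\Delta Q>0$ near the droplet. It was proved in \cite{HW} in the setting described above. Cronvall and Wennman \cite{CW} extended it to real-analytic potentials for which all of $\partial\calS_1$ consists of analytic Jordan curves. A related conjecture of Ameur, Kang, Makarov and Wennman \cite{AKMW} concerns the limit near cusps and double points, where the rescaled droplet is a strip.

\subsection{Summary of the results}
\begin{defn}
We call $\tau$ \emph{regular} if the following hold.
\begin{enumerate}
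\item[(i)] $\Gamma$ consists of finitely many disjoint $C^\infty$ Jordan curves, each of which has an inner collar contained in $\calS_\tau$.
\item[(ii)] $Q$ is $C^\infty$-smooth with $\Delta Q>0$ near $\Gamma$.
\item[(iii)] $\check Q_\tau<Q$ in $\Omega\setminus\{\infty\}$.
\end{enumerate}
If in addition $Q$ is real-analytic near $\Gamma$, we call $\tau$ \emph{analytically regular}.
\end{defn}

Nothing is assumed about the holes of the droplet. The analytically regular values form an open set (Proposition \ref{prop:flow}), and every potential which is $\tau$-admissible in the sense of \cite{HW} is covered.

Let $\Gamma_1,\dots,\Gamma_N$ be the components of $\Gamma$. Let $\phi_l$ map the exterior of $\Gamma_l$ conformally onto $\{|\zeta|>1\}$, with $\phi_l(\infty)=\infty$ and $\phi_l'(\infty)>0$. Let $\tau_l$ be the mass of $2\Delta\check Q_\tau\dA$ enclosed by $\Gamma_l$, so that $\sum\tau_l=\tau$. The harmonic function $\check Q_\tau-\sum\tau_l\log|\phi_l|$ has no conjugate periods in $\Omega$. It therefore equals $\re\calQ$ for a holomorphic function $\calQ$ which is real at infinity.

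Choose integers $n_l$ with $\sum n_l=n$ such that the numbers $\alpha_l=n_l-m\tau_l$ lie in $[-1,1]$. Then $\sum\alpha_l=0$. We put
\[
W=e^{m\calQ}\prod_l\phi_l^{n_l},\qquad
\omega=\prod_l|\phi_l|^{2\alpha_l},\qquad
\varrho=\omega\sqrt{\pi/\Delta Q}.
\]
For $N=1$ we have $\alpha=0$, and $W=\phi_1^ne^{m\calQ}$ is the exponential factor of \cite{HW}. Our main result reads as follows.

\begin{thm}\label{thm:main}
Let $I$ be a compact set of analytically regular values. There are constants $d_0,C>0$ and functions $B_j=B_j(\cdot\,;\tau,\alpha)$ with the following properties. The functions $\phi_l,\calQ,B_j$ extend holomorphically to $\{\dist(z,\Omega_\tau)<d_0\}$. On this set $|B_j|\le C^{j+1}j!$, and
\[
\bigg|\frac{P_{m,n}(z)}{m^{1/4}W(z)}-\sum_{j<\kappa}m^{-j}B_j(z)\bigg|\le C^{\kappa+1}\kappa!\,m^{-\kappa}
\]
for all $\kappa\ge0$ and all $m\ge C$ with $\tau=n/m\in I$. In particular, $\kappa=\lfloor m/C\rfloor$ gives an error $O(e^{-cm})$ for some $c>0$.
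\end{thm}

\begin{cor}\label{cor:zeros}
In this setting there is $d_1>0$ such that, for large $m$, the polynomial $P_{m,n}$ has at most $N-1$ zeros within distance $d_1$ of $\Omega_\tau$.
\end{cor}

To describe the coefficients, we extend $\phi_l$ and $\calQ$ across $\Gamma$, holomorphically in the analytic case and smoothly otherwise. We then put
\[
R=Q-\re\calQ-\sum_l\tau_l\log|\phi_l|.
\]
Near $\Gamma$ we have $R=\hat R^2$, where $\hat R$ is smooth, positive in $\Omega$, and has $|\nabla\hat R|^2=2\Delta Q$ on $\Gamma$. Given a smooth function $b$ near $\Gamma$, choose a smooth function $a$ such that $a=b/\dbar\hat R$ on $\Gamma$ and $\dbar a$ vanishes to infinite order on $\Gamma$. Define
\begin{equation}\label{eq:L}
\Lop b=\tfrac14\dbar b_1,\qquad b_1=(b/\dbar\hat R-a)/\hat R.
\end{equation}
The jet of $\Lop b$ along $\Gamma$ is determined by that of $b$. Finally, let $\Pi$ be the orthogonal projection of $L^2(\Gamma,\varrho\ds)$ onto the Hardy space $H^2(\Omega)$.

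\begin{thm}\label{thm:coeff}
Let $F_0$ be the reproducing kernel of $H^2(\Omega)\subset L^2(\Gamma,\varrho\ds)$ for the point $\infty$, and let
\begin{equation}\label{eq:rec}
F_j=-\Pi\bigg[\omega^{-1}\sum_{k=1}^j\overline{\Lop^k[\omega\bar F_{j-k}]}\bigg],\qquad j\ge1.
\end{equation}
Then the coefficients of Theorem \ref{thm:main} are given by the identity of formal series
\begin{equation}\label{eq:BF}
\sum m^{-j}B_j=\Big(\sum m^{-j}F_j(\infty)\Big)^{-1/2}\sum m^{-j}F_j.
\end{equation}
\end{thm}

The recursion makes sense without analyticity, and so does the expansion.

\begin{thm}\label{thm:smooth}
Let $\tau$ be regular. Then \eqref{eq:rec} and \eqref{eq:BF} define functions $B_j$ which are holomorphic in $\Omega$ and smooth up to $\Gamma$. Extend them smoothly across $\Gamma$, with bounds uniform in $\alpha$. For all $\kappa$ and $A$,
\[
P_{m,n}(z)=m^{1/4}W(z)\Big(\sum_{j<\kappa}m^{-j}B_j(z)+O(m^{-\kappa})\Big)
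\]
as $n=\tau m\to\infty$, uniformly for $\dist(z,\Omega)\le A(m^{-1}\log m)^{1/2}$.
\end{thm}

For the leading term, regularity can be dropped as well. The outer boundary may then have cusps and double points, and there may be contact points in $\Omega$, known as \emph{outposts}.

\begin{thm}\label{thm:sing}
Let $\tau$ satisfy \eqref{eq:growth}, and suppose that $Q$ is real-analytic with $\Delta Q>0$ near the contact set. The outposts form finitely many points and analytic Jordan curves; let $\mathcal O$ be the union of these curves. Let $F_0$ be the reproducing kernel for $\infty$ of $H^2(\Omega)$, equipped with the norm of $L^2(\Gamma\cup\mathcal O,\varrho\ds)$. Then, as $n=\tau m\to\infty$,
\[
\frac{P_{m,n}}{m^{1/4}W}-\frac{F_0}{\sqrt{F_0(\infty)}}\longrightarrow0\quad\text{locally uniformly in }\Omega.
\]
\end{thm}

The next statement shows the limits of what can be true.

\begin{prop}\label{prop:sharp}
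Let $\tau=1$ and $Q_0=\frac12|z|^2$.
\begin{enumerate}
\item[(a)] For $Q=Q_0$ we have $|B_j|\asymp(2\pi)^{-j}(j-1)!$ for large odd $j$.
\item[(b)] There is a potential $Q$ covered by Theorem \ref{thm:main}, with the same $W$ and $B_j$ as $Q_0$, whose polynomial $P_{m,m}$ is that of $Q_0$ times a constant $\ge1+e^{-Cm}$.
\item[(c)] In Theorem \ref{thm:sing} the error can be of exact order $m^{-1/2}$. So an expansion in integer powers of $1/m$ does not exist in that generality.
\end{enumerate}
\end{prop}

We do not obtain rates in Theorem \ref{thm:sing}, nor local asymptotics of $P_{m,n}$ at singular points. Theorems \ref{thm:smooth} and \ref{thm:sing} are proved for fixed $\tau$.

We turn to universality, and assume that \eqref{eq:growth} holds for $\tau=1$. Given points $w_m\to z_0$ with $\Delta Q(z_0)>0$, and directions $\mathrm n_m\in\T$, put
\[
z_m(\xi)=w_m+\frac{\mathrm n_m\xi}{\sqrt{2m\Delta Q(z_0)}},\qquad
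\mathrm k_m(\xi,\eta)=\frac{\mathrm K_m(z_m(\xi),z_m(\eta))}{2m\Delta Q(z_0)}.
\]
Let $-\infty\le a<b\le\infty$. We say that the sets $z_m^{-1}(\calS_1)$ \emph{tend to the strip} $\{a<\re\xi<b\}$ if they eventually contain each compact subset of the strip, and eventually avoid each compact set disjoint from its closure.

\begin{thm}\label{thm:univ}
Suppose that $Q$ is $C^2$-smooth and that $z_m^{-1}(\calS_1)$ tends to the strip $\{a<\re\xi<b\}$. Then there are continuous functions $c_m:\C\to\T$ such that, locally uniformly on $\C^2$,
\[
c_m(\xi)\overline{c_m(\eta)}\,\mathrm k_m(\xi,\eta)\longrightarrow
e^{\xi\bar\eta-\frac12(|\xi|^2+|\eta|^2)}\frac1{\sqrt{2\pi}}\int_{2a}^{2b}e^{-(t-\xi-\bar\eta)^2/2}dt.
\]
\end{thm}

\begin{rem}
If $\partial\calS_1$ is a $C^1$ arc near $z_0$, take $w_m=z_0$ and let $\mathrm n_m$ be the outer normal. The hypothesis then holds with $(a,b)=(-\infty,0)$, which proves Conjecture 1.4.1 of \cite{HW}. The case $(a,b)=(-T,T)$ gives the limit conjectured in \cite{AKMW}.
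\end{rem}

\subsection{Sketch of the main ideas}
As in \cite{HW}, we divide by $W$, solve an approximate problem for the weight $\omega e^{-2mR}$, and return to polynomials by a $\dbar$-correction. The new point is how the approximate problem is solved.

Each step of \eqref{eq:rec} costs two derivatives, so a direct estimate gives only $(2j)!$ and the error $e^{-c\sqrt m}$. We therefore do not estimate the recursion at all. Instead we replace the powers $\phi_l^{-j}$, $j\le K$, by functions that peak along the Laplacian growth of the single curve $\Gamma_l$. Their Gram matrix extends holomorphically in $h=1/m$ to the disk $|h|\le\epsilon/K$. There it stays close to a fixed positive matrix and decays exponentially off the diagonal. We invert it in a weighted norm, in the manner of Combes and Thomas \cite{CT}. Cauchy's estimates on these shrinking disks then give the factor $j!$. Different curves interact only through rapidly decaying entries, so the topology causes no difficulty.

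In Theorem \ref{thm:univ}, the upper bound is the Paley--Wiener argument of \cite{CW}, which builds on \cite{AKM}. The lower bound there uses a global construction. We replace it by a local one, in which a bounded change of weight moves a little curvature from the droplet to the support of a cut-off function. Bounded changes of weight in $\dbar$-estimates go back to \cite{Ho}; compare \cite{DF}.

\subsection{An outline of the presentation}
Section \ref{s:prel} collects standard tools. Section \ref{s:exist} derives Theorem \ref{thm:main} from a key lemma, and Section \ref{s:coeff} treats the coefficients, smooth potentials and zeros. Section \ref{s:rmt} contains the proof of Theorem \ref{thm:univ}. The key lemma is proved in Section \ref{s:key}. Section \ref{s:sing} deals with singular droplets and sharpness.

\subsection{Notation and conventions}
We write $\Delta=\partial\dbar$, $\mathrm{dA}=dx\,dy/\pi$ and $\mathrm{ds}=|dz|/2\pi$. The unit circle is $\T$, and $D(z,r)$ is an open disk. Jordan curves are oriented counterclockwise. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(e^{-2mQ}\mathrm{dA})$, and $\Pol_k$ consists of the polynomials of degree less than $k$. For $p\in\Pol_{n+1}$ we put $\lambda(p)=(p/W)(\infty)$, a positive multiple of the coefficient of $z^n$. The positive constants $c,C$ may change from line to line. They never depend on $m$ or $\alpha$, nor on $\tau\in I$ in the setting of Theorem \ref{thm:main}.

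\section{Preliminaries}\label{s:prel}

\subsection{The obstacle problem}\label{ss:obst}
The function $\check Q_\tau$ is $C^{1,1}$-smooth and equals $\tau\log|z|+O(1)$ at infinity. The contact set is compact and contains $\calS_\tau$, and $\Delta\check Q_\tau=1_{\calS_\tau}\Delta Q$; see \cite{HM}.

Suppose that $Q$ is real-analytic with $\Delta Q>0$ near a boundary point $z_0$ of the contact set. Then the complement of the contact set has a Schwarz function near $z_0$ \cite{HS}. By Sakai's regularity theorem \cite{Sa}, one of the following holds near $z_0$.
\begin{enumerate}
\item[(1)] The complement is one side of an analytic arc.
\item[(2)] The contact set is contained in an analytic arc.
\item[(3)] (Double point.) The contact set is the thin region between two distinct, tangent analytic arcs.
\item[(4)] (Cusp.) The complement is the image of a half-disk under a map $T$. This map is holomorphic in the whole disk, injective on the closed half-disk, and $T-z_0$ has a double zero at the center.
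\end{enumerate}
In particular, $\Gamma$ is real-analytic when $\tau$ is analytically regular.

\subsection{Pointwise estimates}
Let $z$ range over a compact set, and let $v$ be $C^1$-smooth on $D=D(z,m^{-1/2})$. Then
\begin{equation}\label{eq:point}
|v(z)|e^{-mQ(z)}\le Cm^{1/2}\|1_Dv\|+Cm^{-1/2}\sup_D|\dbar v|e^{-mQ}.
\end{equation}
To see this, multiply $v(\xi)$ by $\exp(-mQ(z)-2m\partial Q(z)(\xi-z))$, whose modulus is comparable to $e^{-mQ(\xi)}$ on $D$. Then rescale to the unit disk and apply the Cauchy--Pompeiu formula with a cut-off.

Applying \eqref{eq:point} on the contact set and the maximum principle off it, we get the Bernstein--Walsh inequality of \cite{AHM}:
\begin{equation}\label{eq:BW}
|p|\le Cm^{1/2}\|p\|\,e^{m\check Q_\tau},\qquad p\in\Pol_{n+1}.
\end{equation}

\subsection{Polynomial $\dbar$-methods}
Let $\varphi$ be subharmonic in $\C$ with locally bounded Laplacian. By H\"ormander's theorem \cite{Ho}, the equation $\dbar u=g$ has a solution with
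\begin{equation}\label{eq:Horm}
\int|u|^2e^{-\varphi}\dA\le\int_{\{g\ne0\}}|g|^2\frac{e^{-\varphi}}{\Delta\varphi}\dA,
\end{equation}
provided the right-hand side is finite.

\begin{lem}\label{lem:dbar}
Let $g$ be locally bounded on $\C$ and equal to $WF$ in $\Omega$, where $F$ is bounded and holomorphic. Suppose that $\dbar g\in L^2$ is supported in a part of $\calS_\tau$ where $\Delta Q\ge c$. Then there is $q\in\Pol_{n+1}$ with $\lambda(q)=F(\infty)$ and $\|q-g\|\le Cm^{-1/2}\|\dbar g\|$.
\end{lem}

\begin{proof}
Solve $\dbar u=\dbar g$ using \eqref{eq:Horm} with $\varphi=2m\check Q_\tau\le2mQ$. Near infinity, $u$ is holomorphic and $|u|^2|z|^{-2n}$ is integrable, so $u=O(|z|^{n-1})$. Take $q=g-u$.
\end{proof}

\subsection{Hardy spaces}
We define $H^2(\Omega)$ as the closure in $L^2(\Gamma,\mathrm{ds})$ of the bounded holomorphic functions on $\Omega$. By Cauchy's formula, such a function splits as $f=f(\infty)+\sum f_l$, where $f_l$ is holomorphic outside $\Gamma_l$ and vanishes at infinity. The same formula bounds $f(\infty)$, and $f_l$ on the other curves, by $C\|f\|_{L^2(\Gamma)}$. By subtraction,
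\begin{equation}\label{eq:split}
|f(\infty)|+\sum_l\|f_l\|_{L^p(\Gamma_l)}\le C\|f\|_{L^p(\Gamma)},\qquad p=2,\infty.
\end{equation}
Taking Fej\'er means of $f_l\circ\phi_l^{-1}$, we see that the functions $\phi_l^{-j}$, $j\ge0$, span a dense subspace of $H^2(\Omega)$.

For regular $\tau$, the projection $\Pi$ acts continuously on $C^\infty(\Gamma)$, uniformly in $\alpha$. This follows from the argument of Kerzman and Stein \cite{KS}. Let $\mathbf C$ be the Cauchy projection onto $H^2(\Omega)$, and let $\mathbf C^*$ be its adjoint in $L^2(\varrho\ds)$. Both preserve $C^\infty(\Gamma)$, their difference has a smooth kernel, and $\Pi=\mathbf C^*+(\mathbf C-\mathbf C^*)\Pi$.

\section{Existence of an asymptotic expansion}\label{s:exist}

\subsection{From approximate kernels to polynomials}
Let $\tau$ be regular. For small $r>0$, let $U^r$ be the union of the collars $\{|\log|\phi_l||<r\}$, and put $\Omega^r=\Omega\cup U^r$. We take $r$ so small that $U^r\setminus\Omega\subset\calS_\tau$, and that $\Delta Q\ge c$ and $|\nabla\hat R|\ge c$ on $U^r$. On $\Omega^r$ we have $\omega\asymp1$ and
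\[
|W|^2e^{-2mQ}=\omega\,e^{-2mR}.
\]
Away from $\Gamma$, condition (iii) and \eqref{eq:growth} give $R\ge c(1+\log^+|z|)$. Hence, for each fixed $t>0$,
\begin{equation}\label{eq:tail}
\int_{\Omega^r\setminus\{z\in U^r:\,|\hat R(z)|<t\}}e^{-2mR}\dA=O(e^{-cm}),\qquad c=c(t).
\end{equation}
Let $\chi$ be a smooth cut-off function which is supported in $\Omega^r$ and equals $1$ on $\Omega^{r/2}$.

\begin{lem}\label{lem:finish}
Let $F$ be smooth and bounded on $\Omega^r$ and holomorphic in $\Omega$, with $\re F(\infty)\ge c$. Suppose that $\|\dbar(\chi WF)\|\le\varepsilon$ and
\[
|\langle p,\sqrt m\,\chi WF\rangle-\lambda(p)|\le\varepsilon\|p\|,\qquad p\in\Pol_{n+1}.
\]
Then $\|P_{m,n}-m^{1/4}\chi WF/\sqrt{F(\infty)}\|\le C\varepsilon$.
\end{lem}

\begin{proof}
Put $g=\sqrt m\,\chi WF$. Lemma \ref{lem:dbar} gives $q\in\Pol_{n+1}$ with $\|q-g\|\le C\varepsilon$ and $\lambda(q)=\nu^2$, where $\nu=m^{1/4}\sqrt{F(\infty)}$ has positive real part. Let $\lambda_0=\lambda(P_{m,n})>0$. The polynomial $\lambda_0P_{m,n}$ represents $\lambda$ on $\Pol_{n+1}$, so $\|q-\lambda_0P_{m,n}\|\le C\varepsilon$. Applying $\lambda$, which has norm $\lambda_0$, we get $|\nu^2-\lambda_0^2|\le C\varepsilon\lambda_0$. Since $|\nu+\lambda_0|\ge\lambda_0$, it follows that $|\nu-\lambda_0|\le C\varepsilon$. Thus $\|\nu P_{m,n}-g\|\le C\varepsilon$, and we divide by $\nu$.
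\end{proof}

\subsection{The key lemma}
In the next lemma no polynomials are involved, and $m$ and $\alpha$ are independent parameters. The proof is given in Section \ref{s:key}.

\begin{lem}\label{lem:key}
Let $I$ be as in Theorem \ref{thm:main}. There is $r>0$ such that the following holds for $\tau\in I$, for $\alpha\in[-1,1]^N$ with $\sum\alpha_l=0$, and for all large $m$. There are a band $\mathcal B=\{z\in U^r:|\hat R(z)|<t_m\}\subset U^{r/2}$ with $t_m\ge c$, and a holomorphic function $F$ on $\Omega^r$ with $|F|\le C$ and $F(\infty)\ge c$, with these properties.
\begin{enumerate}
\item[(a)] Every holomorphic function $f$ on $\Omega^r$ satisfies
\[
\bigg|\sqrt m\int_{\mathcal B}f\bar F\omega e^{-2mR}\dA-f(\infty)\bigg|\le Ce^{-cm}\sup_\Gamma|f|.
\]
\item[(b)] There are holomorphic functions $F_j$ on $\Omega^r$, independent of $m$, such that $|F_j|\le C^{j+1}j!$ and $|F-\sum_{j<\kappa}m^{-j}F_j|\le C^{\kappa+1}\kappa!\,m^{-\kappa}$ for all $\kappa$. The same holds for $B=F/\sqrt{F(\infty)}$, with coefficients $B_j$.
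\end{enumerate}
\end{lem}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p\in\Pol_{n+1}$ and $f=p/W$. By \eqref{eq:BW} we have $\sup_\Gamma|f|\le Cm^{1/2}\|p\|$. We split $\langle p,\sqrt m\,\chi WF\rangle$ into the integrals over $\mathcal B$ and over its complement. To the first we apply Lemma \ref{lem:key}(a), and to the second the Cauchy--Schwarz inequality and \eqref{eq:tail}. The function $\dbar(\chi WF)=WF\dbar\chi$ is supported where $R\ge c$. So Lemma \ref{lem:finish} applies with $\varepsilon=Ce^{-c_1m}$ for some $c_1>0$:
\[
\|P_{m,n}-m^{1/4}\chi WB\|\le Ce^{-c_1m}.
\]
Choose $r'<r/2$ such that $R\le c_1/2$ on $\partial\Omega^{r'}$. On this boundary, \eqref{eq:point} gives
\[
|P_{m,n}/(m^{1/4}W)-B|\le Cm^{1/4}e^{-c_1m+mR}\le Ce^{-c_1m/4}.
\]
By the maximum principle the same bound holds throughout $\Omega^{r'}$. Since $e^{-x}\le\kappa!\,x^{-\kappa}$ for $x>0$, the theorem follows from Lemma \ref{lem:key}(b).
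\end{proof}

\section{Algorithmic determination of the coefficients}\label{s:coeff}

\subsection{Collapsing integrals to the boundary}
The following lemma is a dual form of the error function ansatz of \cite{H}. Let $U$ be a bounded open set in which $R=\hat R^2$, where $\hat R$ is smooth with nonvanishing gradient. Assume that $|\nabla\hat R|^2=2\Delta Q$ on $\Gamma=\{\hat R=0\}$.

\begin{lem}\label{lem:collapse}
Let $b\in C_c^\infty(U)$. Let $f$ be smooth on $U$, with $|\dbar f|\le C_Lm|\hat R|^L|f|$ for every $L$. Then
\[
\sqrt m\int fb\,e^{-2mR}\dA=\sum_{k<\kappa}m^{-k}\int_\Gamma f\,\Lop^kb\,\sqrt{\pi/\Delta Q}\ds+O\big(m^{\frac14-\kappa}\|fe^{-mR}\|_{L^2(U)}\big).
\]
The error is uniform when $b$ stays in a bounded subset of $C_c^\infty(U)$.
\end{lem}

\begin{proof}
Choose $a$ in \eqref{eq:L} with compact support. Then
\[
be^{-2mR}=a\,e^{-2mR}\dbar\hat R-\frac{b_1}{4m}\dbar e^{-2mR}.
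\]
The function $E(t)=\int_{-\infty}^te^{-2mx^2}dx-\sqrt{\pi/2m}\,1_{t>0}$ satisfies $|E(t)|\le Cm^{-1/2}e^{-2mt^2}$. In the sense of distributions,
\[
e^{-2mR}\dbar\hat R=\dbar[E(\hat R)]+\sqrt{\pi/2m}\;\dbar1_{\{\hat R>0\}}.
\]
Orient $\Gamma$ so that $\{\hat R>0\}$ lies to the right. Along $\Gamma$ we then have
\begin{equation}\label{eq:dz}
\frac{dz}{2\pi i\,\dbar\hat R}=\sqrt{2/\Delta Q}\ds.
\end{equation}
Integration by parts now gives
\begin{multline*}
\sqrt m\int fbe^{-2mR}\dA=\int_\Gamma fb\sqrt{\pi/\Delta Q}\ds+\frac{\sqrt m}{m}\int f\,\Lop b\,e^{-2mR}\dA\\
-\sqrt m\int\dbar(fa)E(\hat R)\dA+\frac{1}{4\sqrt m}\int b_1\,\dbar f\,e^{-2mR}\dA.
\end{multline*}
The $L^2$ norm of $|\hat R|^Le^{-mR}$ over the support of $a$ and $b$ is $O(m^{-L/2-1/4})$. So the last two terms are $O(m^{-L}\|fe^{-mR}\|_{L^2(U)})$ for every $L$. We iterate $\kappa$ times and estimate the remaining area integral by the Cauchy--Schwarz inequality.
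\end{proof}

\subsection{The recursion and smooth potentials}
The definition of $F_0$ and the recursion \eqref{eq:rec} are together equivalent to
\begin{equation}\label{eq:weak}
\sum_{k=0}^j\int_\Gamma f\,\Lop^k[\omega\bar F_{j-k}]\sqrt{\pi/\Delta Q}\ds=\delta_{j0}f(\infty),\qquad f\in H^2(\Omega),\ j\ge0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:coeff}]
Fix $\tau$, $\alpha$ and a function $f$ in the span of the $\phi_l^{-j}$. Insert the expansion of Lemma \ref{lem:key}(b) into Lemma \ref{lem:key}(a). Expand each term by Lemma \ref{lem:collapse}, after cutting off away from $\Gamma$ at the cost \eqref{eq:tail}. Comparison of the powers of $m$ gives \eqref{eq:weak} for this $f$, and by density for all $f$. Finally, \eqref{eq:BF} follows from $B=F/\sqrt{F(\infty)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The functions $\phi_l$ and $\calQ$ are smooth up to $\Gamma$ by Kellogg's theorem. The kernel $F_0$ is the image under $\Pi$ of $\varrho^{-1}$ times the density of harmonic measure at infinity, so it is smooth too. By induction, so are all $F_j$. We extend them smoothly, with bounds uniform in $\alpha$. The $\dbar$-derivative of each extended function vanishes in $\Omega$ and is flat on $\Gamma$.

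Let $F=\sum_{j<\kappa}m^{-j}F_j$. For $p\in\Pol_{n+1}$, the function $f=p/W$ meets the hypothesis of Lemma \ref{lem:collapse}, and $\|fe^{-mR}\|_{L^2(U^r)}\le C\|p\|$. We expand the term involving $F_j$ to order $\kappa-j$. Then \eqref{eq:weak} and \eqref{eq:tail} give
\[
\langle p,\sqrt m\,\chi WF\rangle=\lambda(p)+O(m^{\frac14-\kappa}\|p\|).
\]
Moreover, $|\dbar(\chi WF)|e^{-mQ}\le C_Lm|\hat R|^Le^{-mR}$ for every $L$, and this decays faster than any power of $m$. By Lemma \ref{lem:finish} and \eqref{eq:point},
\[
\big|P_{m,n}/(m^{1/4}W)-F/\sqrt{F(\infty)}\big|\le Cm^{\frac12-\kappa}e^{mR}\quad\text{near }\Gamma.
\]
Within distance $A(m^{-1}\log m)^{1/2}$ of $\Gamma$ we have $e^{mR}\le m^{CA^2}$. In $\Omega$ we use the maximum principle. As $\kappa$ is arbitrary, we may increase it and discard the surplus terms. The choice of extension of $B_j$ is immaterial, since two extensions differ by a flat function.
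\end{proof}

\subsection{Zeros}
\begin{proof}[Proof of Corollary \ref{cor:zeros}]
Define $G$ on $\Gamma$ by $G\,dz/2\pi i=\bar F_0\varrho\ds$. It is real-analytic, and $\frac1{2\pi i}\oint_\Gamma fG\,dz=f(\infty)$ for $f\in H^2(\Omega)$. Testing with $f=1$ and with $f=(z-w)^{-1}$, $w\notin\bar\Omega$, we see that $G$ extends holomorphically to $\bar\Omega$, with a simple zero at infinity.

On $\Gamma$ we have $F_0G\,dz/i\ge0$. By the argument principle, $F_0G$ has $N$ zeros in $\bar\Omega$, if zeros on $\Gamma$ are counted with half their multiplicity. One of them is the zero of $G$ at infinity. On $\Gamma$, the functions $F_0$ and $G$ have the same zeros with the same multiplicities. Hence $F_0$, and with it $B_0$, has at most $N-1$ zeros in $\bar\Omega$.

If the corollary were false, there would be a sequence with $m\to\infty$ and $(\tau,\alpha)$ convergent, along which $N$ zeros approach $\bar\Omega$. By Theorem \ref{thm:main}, a subsequence of $P_{m,n}/(m^{1/4}W)$ converges uniformly near the limiting set $\bar\Omega$. The reproducing property passes to the limit, because the data depend continuously on $\tau$ (Proposition \ref{prop:flow}). So the limit is the function $B_0$ of the limiting parameters. This contradicts Hurwitz's theorem.
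\end{proof}

\section{Applications to random matrix theory}\label{s:rmt}

We prove Theorem \ref{thm:univ}. In this section $\check Q=\check Q_1$ and $x=\re\xi$, and $o(1)$ is locally uniform in $\xi$.

\subsection{Blow-up of the weights}
By Taylor's formula there are holomorphic quadratic polynomials $H_m$ such that $mQ\circ z_m=x^2+\re H_m+o(1)$.

The functions $m(Q-\check Q)\circ z_m$ have locally uniformly bounded second derivatives, and they eventually vanish on each compact subset of the strip. Any subsequential limit therefore vanishes on the strip and has Laplacian $\frac12$ off it. Its difference from $\dist(x,[a,b])^2$ is harmonic and vanishes on the strip, so it is zero. Hence
\begin{equation}\label{eq:blow}
m\check Q\circ z_m=\vartheta(x)+\re H_m+o(1),\qquad\vartheta(x)=x^2-\dist(x,[a,b])^2.
\end{equation}

Let $\mathcal H_m$ be the space of functions $f=(p\circ z_m)e^{-H_m}$ with $p\in\Pol_m$, normed by
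\[
\|f\|_m^2=\int|p\circ z_m|^2e^{-2mQ\circ z_m}\dA=2m\Delta Q(z_0)\|p\|^2.
\]
Let $L_m$ be its reproducing kernel.

By the Paley--Wiener theorem, the entire functions with $\|f\|_*^2=\int|f|^2e^{-2x^2}\dA<\infty$ are the functions $f(\xi)=\int_\R e^{t\xi}\hat f(t)\,dt$ for which
\[
\|f\|_*^2=\sqrt{2\pi}\int|\hat f(t)|^2e^{t^2/2}dt<\infty.
\]
Let $\mathcal H$ be the subspace of those $f$ for which $\hat f$ is supported in $[2a,2b]$. Its kernel is
\[
L(\xi,\eta)=\frac1{\sqrt{2\pi}}\int_{2a}^{2b}e^{t(\xi+\bar\eta)-t^2/2}dt.
\]

With $c_m=\exp(-i\im H_m-\frac i2\im\xi^2)$, the theorem is equivalent to the locally uniform convergence $L_m\to L$. By \eqref{eq:BW} and \eqref{eq:blow},
\begin{equation}\label{eq:apriori}
|f(\xi)|\le C\|f\|_m\,e^{\vartheta(x)+o(1)},\qquad f\in\mathcal H_m.
\end{equation}
So the kernels $L_m$ form a normal family. By polarization, it is enough to show that $L_m(\eta,\eta)\to L(\eta,\eta)$ for each $\eta$.

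\subsection{The upper bound}
We follow \cite{CW}. Let $f$ be a locally uniform limit of functions in the unit balls of $\mathcal H_m$. Then $\|f\|_*\le1$ by Fatou's lemma, and $|f|\le Ce^{\vartheta(x)}$ by \eqref{eq:apriori}.

If $b<\infty$, the function $fe^{-2b\xi}$ is bounded for $x\ge b$ and square integrable on the line $x=b$. It therefore lies in the Hardy space of this half-plane, and $\hat f$ vanishes for $t>2b$. Similarly, $\hat f$ vanishes for $t<2a$. Thus $f\in\mathcal H$ and $|f(\eta)|^2\le L(\eta,\eta)$. Applying this to the normalized kernels, we get $\limsup L_m(\eta,\eta)\le L(\eta,\eta)$.

\subsection{The lower bound}
Let $\hat f$ be bounded, with compact support in $(2a,2b)$. Such $f$ are dense in $\mathcal H$, and by Plancherel's theorem $\int|f|^2e^{-2\vartheta}\dA<\infty$.

Fix a compact interval $J\subset(a,b)$ of positive length, and let $M$ be large. Let $\nu_1$ and $\nu_2$ be the uniform probability measures on $D(0,2M)$ and on the rectangle $J\times[3M,4M]$, respectively. Put
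\[
\psi_M(\xi)=\int\log|\xi-w|^2\,d(\nu_1-\nu_2)(w).
\]
After dilation by $1/M$, both measures live in a fixed disk and give mass $O(r)$ to disks of radius $r$. Hence $|\psi_M|\le C$, with $C$ independent of $M$.

On the rectangle, $\Delta\psi_M=O(1/M)$, while $\Delta(2m\check Q\circ z_m)=1+o(1)$. So for fixed large $M$ and all large $m$, the weight
\[
\varphi=2m\check Q\circ z_m+\psi_M
\]
is subharmonic in $\C$, and $\Delta\varphi\ge1/(4M^2)$ on $D(0,2M)$.

Let $\chi_M$ be a cut-off function supported in $D(0,2M)$, equal to $1$ on $D(0,M)$, with $|\dbar\chi_M|\le C/M$. The factors $M^2$ cancel in \eqref{eq:Horm}. In view of \eqref{eq:blow}, we obtain solutions of $\dbar u_m=fe^{H_m}\dbar\chi_M$ with
\[
\limsup_{m\to\infty}\int|u_m|^2e^{-2m\check Q\circ z_m}\dA\le C\int_{|\xi|\ge M}|f|^2e^{-2\vartheta}\dA=:\varepsilon_M^2.
\]

The entire function $\chi_Mfe^{H_m}-u_m$ is square integrable with respect to $e^{-2m\check Q\circ z_m}\mathrm{dA}$, so it is a polynomial of degree less than $m$. Thus $f_m=\chi_Mf-u_me^{-H_m}$ lies in $\mathcal H_m$. Since $\check Q\le Q$, and since $u_m$ is holomorphic in $D(0,M)$, we have
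\[
\limsup\|f_m\|_m\le\|f\|_*+\varepsilon_M,\qquad
\limsup|f_m(\eta)-f(\eta)|\le C_\eta\varepsilon_M.
\]
Now $L_m(\eta,\eta)\ge|f_m(\eta)|^2/\|f_m\|_m^2$, and $\varepsilon_M\to0$ as $M\to\infty$. Therefore $\liminf L_m(\eta,\eta)\ge|f(\eta)|^2/\|f\|_*^2$. Taking the supremum over $f$ completes the proof of Theorem \ref{thm:univ}. \qed

\section{Proof of the key lemma}\label{s:key}

\subsection{Laplacian growth}
For a single curve, the analyticity of weighted Laplacian growth is known from \cite{HS}. We need a version with parameters, which we derive from the implicit function theorem.

\begin{lem}\label{lem:one}
Let $R$ be real-analytic near $\T$, with $R=0$, $\nabla R=0$ and $\Delta R>0$ on $\T$. Let $X$ be the space of bounded real harmonic functions on a fixed annulus around $\T$. There is $\rho<1$ such that for $(p,s)$ near the origin of $X\times\R$ there exist an analytic Jordan curve $\Gamma(p,s)$ and a function
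\[
v(p,s)=s\log|z|+\re g(p,s)
\]
with the following properties.
\begin{enumerate}
\item[(a)] $R+p-v$ and its gradient vanish on $\Gamma(p,s)$.
\item[(b)] $g$ is bounded and holomorphic in $|z|>\rho$, and real at infinity. Both $g$ and the exterior conformal map of $\Gamma(p,s)$ depend real-analytically on $(p,s)$, uniformly in this region. Moreover, $g(0,0)=0$ and $\Gamma(0,0)=\T$.
\item[(c)] Under a variation $(\dot p,\dot s)$ we have $\dot v=\dot p$ on $\Gamma(p,s)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal A$ be the Banach algebra of functions $\sum f_k\zeta^k$ on $\T$ with norm $\sum|f_k|\rho_1^{-|k|}$, where $\rho_1<1$ is close to $1$. Complex conjugation is an isometry of $\mathcal A$. Let $\mathcal A_-$ be the real subspace on which $f_0\in\R$ and $f_k=0$ for $k>0$. For small $w\in\mathcal A_-$, put $\psi=\zeta(1+w)$ and
\[
\mathcal F(w,p)=2\psi\cdot[\partial(R+p)]\circ\psi\quad\text{on }\T.
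\]
Expansion in powers of $w$ and $\bar w$ shows that $\mathcal F$ is a real-analytic map into $\mathcal A$. It vanishes at the origin, where its derivative in $w$ is $\dot w\mapsto4\Delta R\,\re\dot w$. This is an isomorphism of $\mathcal A_-$ onto the real-valued elements of $\mathcal A$. Such an element is uniquely and freely determined by its coefficients of positive index and its real mean. By the analytic implicit function theorem, the equations
\[
\mathcal F_k=0\quad(k>0),\qquad\re\mathcal F_0=s
\]
have a solution $w(p,s)$ which is real-analytic near the origin.

For small $w$, the map $\psi$ is univalent in a fixed exterior disk of radius less than $1$. Put $\Gamma(p,s)=\psi(\T)$ and $H(z)=\mathcal F(\psi^{-1}(z))/z$. Then $H$ is holomorphic for $|z|>\rho$, with a suitable $\rho<1$. It equals $2\partial(R+p)$ on the curve, and $H=\mathcal F_0/z+O(z^{-2})$ at infinity. Since $\re\oint H\,dz=\oint d(R+p)=0$, the number $\mathcal F_0$ is real, and so equals $s$.

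Let $g'=H-s/z$. Then $\nabla(R+p-v)=0$ on the curve, and we choose the real constant of integration so that $R+p-v=0$ there. This proves (a) and (b). For (c), differentiate the identity $(R+p-v)\circ\psi=0$ and use (a).
\end{proof}

\begin{prop}\label{prop:flow}
Let $\tau_0$ be analytically regular. Then so is every nearby $\tau$. The functions $\phi_l$, $\calQ$ and $R$ extend analytically to a fixed neighborhood of $\Gamma$ and depend analytically on $\tau$. Moreover, there are functions $u_l(z,s)$, holomorphic and uniformly bounded for $|\phi_l(z)|>e^{-c}$ and complex $|s|<c$, with the following property. If $s$ is real and
\[
\Phi_l(z,s)=s\log\phi_l(z)+s^2u_l(z,s),
\]
then $R-\re\Phi_l(\cdot,s)$ and its gradient vanish on a Jordan curve which tends to $\Gamma_l$ as $s\to0$.
\end{prop}

\begin{proof}
To begin with, $R$, $\Omega$ and $\phi_l$ refer to $\tau_0$. Apply Lemma \ref{lem:one} in the coordinate $\phi_l$, with a thin annulus, and call the resulting function $v^{(l)}(p,s)$. Let $Y_l$ be the space of bounded harmonic functions on $\{|\phi_l|>\rho\}$ which vanish at infinity. For unknowns $y_l\in Y_l$ and $s_l,c_0\in\R$, put
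\[
v_l=y_l+s_l\log|\phi_l|,\qquad p_l=-\sum_{l'\ne l}v_{l'},\qquad v=c_0+\sum_lv_l.
\]
We wish to solve the system
\begin{equation}\label{eq:system}
c_0+v_l=v^{(l)}(p_l,s_l)\quad(1\le l\le N),\qquad\sum_ls_l=\tau-\tau_0.
\end{equation}
The logarithmic terms cancel, so the $l$-th equation takes place in $\R\oplus Y_l$. The restriction maps which produce $p_l$ are compact. Hence the linearization at the origin is Fredholm of index $0$.

For an element of its kernel, the function $v$ is bounded and harmonic in $\Omega$, and it vanishes on $\Gamma$ by Lemma \ref{lem:one}(c). So $v=0$. The fluxes of $v$ give $s_l=0$, and its value at infinity gives $c_0=0$. Each $y_l=-\sum_{l'\ne l}y_{l'}$ then extends harmonically to the sphere, and vanishes. The implicit function theorem therefore solves \eqref{eq:system}, analytically in $\tau$.

Near $\Gamma_l$ we have $R-v=R+p_l-v^{(l)}(p_l,s_l)$, which vanishes to second order on a curve close to $\Gamma_l$. Define $q=Q-R+v$ outside the new curves. Inside them, let $q=Q$ in the collars and $q=\check Q_{\tau_0}$ further in. Then $q$ is $C^{1,1}$-smooth and subharmonic, and $q=\tau\log|z|+O(1)$ at infinity.

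We have $q<Q$ outside the new curves. In the collars this holds because $R-v$ is strictly convex in the normal direction. Elsewhere it holds because $R\ge c(1+\log^+|z|)$ and $|v|\le C|\tau-\tau_0|(1+\log^+|z|)$. So $q\le Q$ everywhere, and $q$ is harmonic wherever $q<Q$. By the maximum principle, $q=\check Q_\tau$. This proves the first two assertions, and shows that the function $R$ for the parameter $\tau$ is $R-v$.

Finally, define $\Phi_l$ by $\re\Phi_l(\cdot,s)=v^{(l)}(p_l,s_l+s)-v^{(l)}(p_l,s_l)$. The vanishing property is Lemma \ref{lem:one}(a). By Lemma \ref{lem:one}(c), the $s$-derivative of $\re\Phi_l$ at $s=0$ is the Green function $\log|\phi_l|$ of the new curve. The remainder has the form $s^2\re u_l$ by Lemma \ref{lem:one}(b).
\end{proof}

By this proposition and compactness, all bounds below are uniform for $\tau\in I$.

\subsection{Complexification of the inner product}
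Write $\hat R(z,w)$ and $\omega(z,w)$ for the polarizations. These are holomorphic in $(z,w)$ and reduce to $\hat R$ and $\omega$ for $w=\bar z$. Since $\dbar\hat R\ne0$, the equation $\hat R(z,w)=t$ has a solution $w=\sigma(z,t)$, holomorphic for $z$ near $\Gamma$ and small complex $t$. For real $t$ this is the Schwarz function of the level curves $\{\hat R=t\}$. Put
\[
a(z,t)=\omega(z,\sigma(z,t))\,\partial_t\sigma(z,t).
\]
We write $g^*(w)=\overline{g(\bar w)}$. If $g$ depends on a complex parameter, we conjugate the parameter as well, so that $g^*$ is holomorphic in it.

Fix $\delta\in(0,1)$ so small that $\sigma$ and $a$ are holomorphic on $U^{2\delta}$ for small $t$, with $|a|\asymp1$. We also require that $u_l$ is defined for $|\phi_l|>e^{-2\delta}$, and that $|\phi_{l'}|\ge e^{2\delta}$ on the $l$-th collar of $U^{2\delta}$ when $l'\ne l$. On the $l$-th collar,
\begin{equation}\label{eq:reflect}
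\phi_l(z)\,\phi_l^*(\sigma(z,t))=1+O(|t|).
\end{equation}

Let $\epsilon>0$ be small and $K_0$ large; both are fixed in Subsection \ref{ss:invert}. For an integer $K\ge K_0$ and complex $h$ with $|h|\le\epsilon/K$, define
\[
\Top g(z)=\int_{-\sqrt K}^{\sqrt K}g^*(\sigma(z,\sqrt h\,x))\,a(z,\sqrt h\,x)\,e^{-2x^2}dx,\qquad
[f,g]=\frac1{2\pi i}\oint_\Gamma f\,\Top g\,dz.
\]
These expressions are even in $\sqrt h$, hence holomorphic in $h$. Note that $|\sqrt h\,x|\le\sqrt\epsilon$.

In the coordinates given by the level curves we have $\mathrm{dA}=(2\pi i)^{-1}\partial_t\sigma\,dt\wedge dz$. By Cauchy's theorem, the integral over each level curve may be moved to $\Gamma$. So for $h=1/m>0$ we have the exact identity
\begin{equation}\label{eq:exact}
[f,g]=\sqrt m\int_{\{|\hat R|<\sqrt{K/m}\}}f\bar g\,\omega e^{-2mR}\dA,
\end{equation}
where the integral is over a band around $\Gamma$, and $f,g$ are holomorphic in sufficiently wide collars.

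\subsection{The Gram matrix}
We use the indices $\mu=(l,j)$ with $j\ge1$, together with one more index $0$. We put $|\mu|=j$ and $|0|=0$. Let $e_0=1$ and, for $1\le j\le K$,
\[
e_{l,j}(z,h)=\exp\big(h^{-1}\Phi_l(z,-hj)\big)=\phi_l(z)^{-j}\exp\big(hj^2u_l(z,-hj)\big).
\]
We agree that the index $0$ belongs to every curve, with $e_{l,0}=e_0$. The derivative of $s^2u_l$ in $s$ is $O(|s|)$. Hence
\begin{equation}\label{eq:ratio}
e_{l,j}/e_{l,k}=\phi_l^{k-j}\exp\big(O(\epsilon|j-k|)\big),\qquad0\le j,k\le K.
\end{equation}
For $|\mu|,|\nu|\le K$, define
\[
G^K_{\mu\nu}(h)=[e_\mu(\cdot,h),e_\nu(\cdot,\bar h)],\qquad
G^0_{\mu\nu}=\int_\Gamma e_\mu(\cdot,0)\overline{e_\nu(\cdot,0)}\,\varrho\ds.
\]
The matrix $G^K$ is holomorphic in $h$. By \eqref{eq:dz}, the matrix $G^0$ results from the same formula as $G^K$ if we put $h=0$ and integrate over all real $x$.

\begin{lem}\label{lem:gram}
Let $\eta=\sqrt\epsilon+e^{-K_0/2}$ be small enough. Then, with $d=\big||\mu|-|\nu|\big|$,
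\[
|G^0_{\mu\nu}|\le Ce^{-\delta d},\qquad|G^K_{\mu\nu}(h)-G^0_{\mu\nu}|\le C\eta\,e^{-\delta d/2},
\]
where $C$ does not depend on $\epsilon$, $K_0$, $K$ or $h$.
\end{lem}

\begin{proof}
By continuity we may assume $h\ne0$. We estimate the contribution of a single curve $\Gamma_l$.

\emph{Case 1: both indices belong to $\Gamma_l$.} Write $\mu=(l,j)$ and $\nu=(l,k)$, and drop the subscript $l$. For $z$ in the $l$-th collar of $\overline{U^\delta}$, and small $t$ and $s$, put
\[
E(z,t,s)=2t^2-\Phi(z,s)-\Phi^*(\sigma(z,t),s).
\]
This is single-valued, since by \eqref{eq:reflect} the two logarithms combine to a principal logarithm. We have $E(z,t,0)=2t^2$. So $E(z,\cdot,s)$ has a unique small critical point $t_c(z,s)=O(|s|)$, which is holomorphic in $(z,s)$.

For real $s$, the function $E$ is the polarization of $2(R-\re\Phi)$, evaluated at $(z,\sigma(z,t))$. Let $z$ lie on the curve given by Proposition \ref{prop:flow}. Then both $E$ and $\partial_tE$ vanish at $t=\hat R(z)$. So the critical value $E(z,t_c,s)$ vanishes on a curve for each small real $s$. Being holomorphic, it vanishes identically. Therefore
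\[
E=2(t-t_c)^2(1+\beta),
\]
where $\beta(z,t,s)$ is holomorphic and $O(|s|)$.

Now take $s=-hk$, so that $|s|\le\epsilon$. The point $x_c=t_c/\sqrt h$ satisfies $|x_c|\le C\sqrt{\epsilon K}$, and
\[
e_k\Top e_k=\int_{-\sqrt K}^{\sqrt K}e^{-2(x-x_c)^2(1+\beta)}a(z,\sqrt h\,x)\,dx.
\]
Move the path of integration to $x_c+[-\sqrt K,\sqrt K]$. On the two connecting segments the exponential is at most $e^{-K}$ in modulus. On the new path, $x-x_c$ is real, $\beta=O(\epsilon)$ and $a=a(z,0)+O(\sqrt\epsilon)$. We conclude that
\begin{equation}\label{eq:saddle}
e_k\Top e_k=\sqrt{\pi/2}\,a(z,0)+O(\eta)
\end{equation}
throughout the collar.

The contributions of $\Gamma_l$ to $G^K_{\mu\nu}$ and $G^0_{\mu\nu}$ are, respectively,
\[
\frac1{2\pi i}\oint\frac{e_j}{e_k}\,(e_k\Top e_k)\,dz\qquad\text{and}\qquad
\frac1{2\pi i}\oint\phi^{k-j}\sqrt{\pi/2}\,a(z,0)\,dz.
\]
Move the contour to $|\phi|=e^{\delta}$ if $j\ge k$, and to $|\phi|=e^{-\delta}$ otherwise. The second integral is $O(e^{-\delta d})$. By \eqref{eq:ratio} and \eqref{eq:saddle}, the difference of the two is $O(\eta(1+d)e^{-(\delta-C\epsilon)d})$.

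\emph{Case 2: at least one index does not belong to $\Gamma_l$.} Move the contour to $|\phi_l|=e^\delta$ if $\mu$ belongs to $\Gamma_l$, and to $|\phi_l|=e^{-\delta}$ otherwise. Put $d'=|\mu|+|\nu|\ge d$. By \eqref{eq:reflect} and the choice of $\delta$, on this contour
\[
|e_\mu(z,0)\,e_\nu^*(\sigma(z,0),0)|\le e^{-\delta d'}.
\]
Passing from $0$ to $h$ multiplies the integrand by $\exp(O(\sqrt\epsilon(1+d')))$. Truncating the Gaussian integral causes a relative error $O(e^{-K})$. So the contribution to $G^0_{\mu\nu}$ is $O(e^{-\delta d'})$, and the difference is $O(\eta(1+d')e^{-(\delta-C\sqrt\epsilon)d'})$.
\end{proof}

\subsection{Inversion in weighted norms}\label{ss:invert}
By \eqref{eq:split} and Parseval's identity, $G^0\ge c$ as a Hermitian form on $\ell^2$. For $0\le\theta\le\delta/4$, put $\|x\|_\theta^2=\sum e^{2\theta|\mu|}|x_\mu|^2$.

Each value of $|\mu|$ is taken by at most $N$ indices. So Lemma \ref{lem:gram} and the Schur test show that the matrix $(e^{\theta|\mu|}G^K_{\mu\nu}e^{-\theta|\nu|})$ differs from the corresponding section of $G^0$ by $O(\theta+\eta)$ in operator norm. We first fix a small $\gamma\in(0,\delta/32)$, and then $K_0$ and $\epsilon$, so that the real part of this matrix is at least $c/2$ for all $\theta\in[0,8\gamma]$. We also take $\sqrt\epsilon$ much smaller than $\gamma$. Then $G^K(h)^{-1}$ is uniformly bounded in each of the norms $\|\cdot\|_\theta$, $0\le\theta\le8\gamma$.

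Let $x^K(h)$ be the solution of $\sum_\nu G^K_{\mu\nu}x^K_\nu=\delta_{\mu0}$, and put
\[
F^K(z,h)=\sum_{|\nu|\le K}\overline{x^K_\nu(\bar h)}\,e_\nu(z,h).
\]
This function is holomorphic in $(z,h)$. We have $\|x^K\|_{8\gamma}\le C$, and $|e_\nu|\le e^{3\gamma|\nu|}$ on $\Omega^{2\gamma}$ by \eqref{eq:ratio}. Also, $\re x^K_0=\re\langle G^Kx^K,x^K\rangle_{\ell^2}\ge c\|x^K\|_0^2$, and $\|x^K\|_0\ge c$ because $G^K$ is bounded. Thus
\begin{equation}\label{eq:Fbound}
|F^K|\le C\quad\text{on }\Omega^{2\gamma},\qquad\re F^K(\infty,h)\ge c.
\end{equation}
For $h>0$, the matrix $G^K$ is Hermitian by \eqref{eq:exact}, so $F^K(\infty,h)$ is real. In this case the definition gives
\begin{equation}\label{eq:galerkin}
[e_\mu,F^K]=\delta_{\mu0},\qquad|\mu|\le K.
\end{equation}

\begin{lem}\label{lem:consist}
For $|h|\le\epsilon/(K+1)$ we have $|F^{K+1}-F^K|\le Ce^{-4\gamma K}$ on $\Omega^{2\gamma}$.
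\end{lem}

\begin{proof}
For $|\mu|,|\nu|\le K$, the difference $G^{K+1}_{\mu\nu}-G^K_{\mu\nu}$ is an integral over $z\in\Gamma$ and $K\le x^2\le K+1$. By \eqref{eq:reflect} and \eqref{eq:ratio}, the integrand is $O(e^{-2K+C\sqrt\epsilon K})=O(e^{-K})$.

Extend $x^K$ by zero and insert it into the system for $K+1$. The residual is $O(e^{-K})$ in the rows with $|\mu|\le K$. In the rows with $|\mu|=K+1$ it is at most
\[
C\sum_{k\le K}e^{-\delta(K+1-k)/2}e^{-8\gamma k}\le Ce^{-8\gamma K}.
\]
So the residual has $\|\cdot\|_{4\gamma}$-norm $O(e^{-4\gamma K})$, and hence so does $x^{K+1}-x^K$. The bound $|e_\nu|\le e^{3\gamma|\nu|}$ finishes the proof.
\end{proof}

\begin{lem}\label{lem:complete}
Let $0<h\le\epsilon/K$, and let $f$ be holomorphic on $\Omega^{2\gamma}$. Then
\[
|[f,F^K]-f(\infty)|\le Ce^{-\gamma K/2}\sup_\Gamma|f|.
\]
\end{lem}

\begin{proof}
Assume that $\sup_\Gamma|f|=1$, and write $f=f(\infty)+\sum f_l$ as in \eqref{eq:split}. Fix $l$, and consider the functionals
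\[
M_k(g)=\frac1{2\pi i}\oint_{\Gamma_l}\frac{g}{e_{l,k}}\frac{d\phi_l}{\phi_l},\qquad1\le k\le K.
\]
By \eqref{eq:ratio} and a shift of the contour, $M_k(e_{l,j})=\delta_{jk}+O(\epsilon e^{-\delta|j-k|/2})$. So this matrix has a bounded inverse on $\ell^\infty$. Moreover, $M_k(f_l)=O(e^{C\epsilon K})$. Hence there are numbers $a_j=O(e^{C\epsilon K})$ such that all $M_k$ annihilate
\[
r_l=f_l-\sum_{j=1}^Ka_je_{l,j}.
\]

If $r_l$ had a zero of exact order $k\le K$ at infinity, then $M_k(r_l)$ would be nonzero. So $r_l$ vanishes there to order greater than $K$. By the maximum principle,
\[
|r_l|\le CKe^{C\epsilon K}|\phi_l|^{-K}\quad\text{outside }\Gamma_l.
\]
By \eqref{eq:galerkin}, we have $[f,F^K]-f(\infty)=\sum_l[r_l,F^K]$. By \eqref{eq:reflect} and \eqref{eq:Fbound}, the function $\Top F^K$ is bounded and holomorphic on $\overline{U^\gamma}$. We move the contour in $[r_l,F^K]$ to $\Omega\cap\partial U^\gamma$. There $|\phi_l|\ge e^\gamma$, and the claim follows.
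\end{proof}

\subsection{Summation over shrinking disks}
\begin{proof}[Proof of Lemma \ref{lem:key}]
Let $r=2\gamma$, $h=1/m$ and $K_m=\lfloor\epsilon m\rfloor$. Put $t_m=\sqrt{K_m/m}$ and $F=F^{K_m}(\cdot,h)$. Then $\mathcal B\subset U^\gamma$, because $\sqrt\epsilon$ is much smaller than $\gamma$. The bounds on $F$ are \eqref{eq:Fbound}, and part (a) follows from \eqref{eq:exact} and Lemma \ref{lem:complete}.

For part (b), put $g_{K_0}=F^{K_0}$, and $g_K=F^K-F^{K-1}$ for $K>K_0$. By Lemma \ref{lem:consist}, $|g_K|\le Ce^{-4\gamma K}$ for $|h|\le\epsilon/K$. So the Taylor coefficients of $g_K$ in $h$ satisfy $|g_{K,j}|\le Ce^{-4\gamma K}(K/\epsilon)^j$. Define $F_j=\sum_Kg_{K,j}$. Since
\begin{equation}\label{eq:fact}
\sum_Ke^{-4\gamma K}K^j\le C^{j+1}j!,
\end{equation}
we obtain $|F_j|\le C^{j+1}j!$. Next,
\[
F-\sum_{j<\kappa}h^jF_j=\sum_{K\le K_m}\Big(g_K(h)-\sum_{j<\kappa}g_{K,j}h^j\Big)-\sum_{K>K_m}\sum_{j<\kappa}g_{K,j}h^j.
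\]
The term of index $K$ is at most $C(\kappa+1)e^{-4\gamma K}(Kh/\epsilon)^\kappa$. In the first sum this follows from the Schwarz lemma. In the second it holds because $Kh/\epsilon>1$. By \eqref{eq:fact}, the total is at most $C^{\kappa+1}\kappa!\,h^\kappa$.

By \eqref{eq:Fbound}, the functions $F^K/\sqrt{F^K(\infty,\cdot)}$ are also holomorphic and bounded, and they obey the estimate of Lemma \ref{lem:consist}. The same argument therefore applies to $B$.
\end{proof}

\section{Singular droplets and sharpness}\label{s:sing}

\subsection{The geometry of the contact set}
Assume the hypotheses of Theorem \ref{thm:sing}, and recall the four cases of Subsection \ref{ss:obst}. In case (2), $\check Q_\tau$ is harmonic near $z_0$, so $Q-\check Q_\tau$ is real-analytic there. Its zeros are then isolated or fill the arc. In the other cases, the contact set agrees with $\calS_\tau$ near $z_0$.

By compactness, the outposts form finitely many points and analytic Jordan curves, at a positive distance from $\calS_\tau$. Likewise, $\Gamma$ has finitely many components, and it is analytic apart from finitely many cusps and double points.

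Fix $l$, and let $\psi=\phi_l^{-1}$. By the local description and Schwarz reflection, $\psi$ extends holomorphically across $\T$. So do $\calQ\circ\psi$ and $W\circ\psi$, since $\re\calQ\circ\psi$ is real-analytic on $\T$. In this coordinate,
\[
R\circ\psi=(|\zeta|-1)^2R_0(\zeta),
\]
where $R_0$ is real-analytic near $\T$ and equals $2|\psi'|^2\Delta Q\circ\psi$ on $\T$.

Let $Z_l\subset\T$ be the finite set which $\psi$ maps to singular points. Put $d(\zeta)=\dist(\zeta,Z_l)$, or $d=1$ if $Z_l$ is empty. For large $L$ and small $c$, the set $E_l=\{1-c\,d(\zeta)^L<|\zeta|<1\}$ has the following two properties.
\begin{enumerate}
\item[(A)] $R_0\ge c\,d^L$ on $E_l\cup\{1\le|\zeta|\le1+c\}$.
\item[(B)] $\psi$ maps $E_l$ injectively into $\calS_\tau$.
\end{enumerate}

For (A), note that $R_0>0$ on the closed annulus, except possibly on $Z_l$. The \L ojasiewicz inequality \cite{BM} gives the bound on the annulus, and Lipschitz continuity extends it to $E_l$.

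Property (B) needs proof only near $Z_l$. Two distinct analytic arcs have a finite order of contact. So at distance $\rho$ from a double point, the droplet has width at least $c\rho^{L'}$ for some $L'$, and any $L>L'$ will do. At a cusp $z_0$, the map $\sqrt{\psi-z_0}$ is locally conformal. It takes $\T$ to an analytic arc which is distinct from its reflection in the origin, and the droplet lifts to the region between these two arcs. So the same argument applies.

\subsection{The leading term}
\begin{proof}[Proof of Theorem \ref{thm:sing}]
We may pass to a subsequence along which $\alpha$ converges. The weights $\varrho$ then converge uniformly, and so the kernels $F_0$ converge in norm. Let $|\cdot|_\varrho$ and $F_0$ refer to the limiting weight on $\Gamma\cup\mathcal O$. Put $f_m=P_{m,n}/(m^{1/4}W)$.

\emph{Step 1: the norm of a limit.} Square \eqref{eq:point} and integrate along $\Gamma$. Since $\Gamma$ meets each disk of radius $r$ in length $O(r)$, we obtain $\int_\Gamma|f_m|^2\ds\le C$. So a subsequence converges to some $f$, weakly in $H^2(\Omega)$ and locally uniformly in $\Omega$.

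Let $b$ be smooth and supported in a thin neighborhood $U$ of a compact subset of the nonsingular part of $\Gamma\cup\mathcal O$. Then $\sqrt m\int_U|f_m|^2\omega e^{-2mR}\dA\le1$. By Lemma \ref{lem:collapse} and the Cauchy--Schwarz inequality,
\[
\Big|\int f\bar b\,\varrho\ds\Big|=\lim\sqrt m\,\Big|\int f_m\bar b\,\omega e^{-2mR}\dA\Big|
\le\lim\Big(\sqrt m\int|b|^2\omega e^{-2mR}\dA\Big)^{1/2}=|b|_\varrho.
\]
Hence $|f|_\varrho\le1$.

\emph{Step 2: trial polynomials.} Let $F$ be a finite linear combination of the $\phi_l^{-j}$, multiplied by
\[
\prod_l\prod_{\zeta\in Z_l}\Big(\frac{\phi_l-\zeta}{\phi_l-(1-\varepsilon)\zeta}\Big)^L.
\]
As $\varepsilon\to0$, this factor tends to $1$ boundedly and almost everywhere. So such $F$ are dense in $H^2(\Omega)$. Each $F\circ\psi$ is holomorphic near $\T$ and is $O(d^L)$.

Choose a cut-off function on $E_l$ which equals $1$ for $1-|\zeta|\le c\,d^L/3$, vanishes for $1-|\zeta|\ge2c\,d^L/3$, and has gradient $O(d^{-L})$. By (B), these functions define a function $\chi$ on $\C$ which equals $1$ on $\Omega$ and vanishes off $\bar\Omega\cup\bigcup_l\phi_l^{-1}(E_l)$.

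The function $g=\chi WF$ is locally bounded, and locally Lipschitz off the singular points. By (A) and the conformal invariance of the Dirichlet integral, $\|\dbar g\|\le C$. Lemma \ref{lem:dbar} gives $q\in\Pol_{n+1}$ with $\lambda(q)=F(\infty)$ and $\|q-g\|\le Cm^{-1/2}$.

We claim that $\sqrt m\,\|g\|^2\to|F|_\varrho^2$. Near $\Gamma_l$, use the variables $\arg\zeta$ and $y=\sqrt m(|\zeta|-1)$. By (A), the integrand is at most
\[
Cd^{2L}e^{-cy^2d^L}\le C\min(1,y^{-4}),
\]
so dominated convergence applies. Near $\mathcal O$ we use Laplace's method.

Near an isolated outpost, choose coordinates $(x,y)$ centered there with $\partial_x^2R>0$. Then $R\ge\min_xR(\cdot,y)+c(x-x(y))^2$, where $x(y)$ is the minimum point. The minimum is positive for $y\ne0$, so this point contributes $o(1)$. The rest of $\Omega$ contributes an exponentially small amount. This proves the claim.

\emph{Step 3: conclusion.} We have $\lambda(P_{m,n})\ge|\lambda(q)|/\|q\|$, so Step 2 gives $f(\infty)\ge|F(\infty)|/|F|_\varrho$. By density, $f(\infty)\ge\sqrt{F_0(\infty)}=|F_0|_\varrho$. Together with $|f|_\varrho\le1$, this is the case of equality in the Cauchy--Schwarz inequality. Hence $f=F_0/\sqrt{F_0(\infty)}$. Since the subsequence was arbitrary, the theorem follows.
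\end{proof}

\subsection{Sharpness}
\begin{proof}[Proof of Proposition \ref{prop:sharp}]
For $Q_0$, the droplet is the closed unit disk and $W=e^{m/2}z^m$.

(a) By Stirling's series,
\[
\frac{P_{m,m}}{m^{1/4}W}=\Big(\frac{m^{m+1/2}e^{-m}}{m!}\Big)^{1/2}\sim(2\pi)^{-1/4}\exp\sum_{j\ge1}g_jm^{-j}.
\]
Here $g_j=0$ for even $j$, and $|g_j|\asymp(2\pi)^{-j}(j-1)!$ for odd $j$. We have $\sum\prod_i(j_i-1)!\le3^k(j-k)!$, where the sum is over positive integers with $j_1+\dots+j_k=j$. So the nonlinear terms of the exponential contribute only $O((2\pi)^{-j}(j-2)!)$ to $B_j$.

(b) Add to $Q_0$ a nonzero, nonnegative, smooth radial function supported in $2<|z|<3$. This changes neither $\check Q_1$ nor the germ of $Q$ along $\Gamma$. So $W$ and the $B_j$ are unchanged. The polynomial $P_{m,m}$ is still a multiple of $z^m$, but $\|z^m\|$ decreases by a relative amount of at least $e^{-Cm}$.

(c) Choose a smooth potential $Q\le Q_0$ which equals $Q_0$ off $D=D(2,\frac12)$. Arrange that $Q-\frac12-\log|z|$ equals $|z-2|^2$ near $2$ and is positive elsewhere in $D$. Then $\check Q_1$ is unchanged, and $2$ is an isolated outpost.

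The polynomial $p=P_{m,m}/\lambda(P_{m,m})$ has the least norm among the elements of $\Pol_{m+1}$ with $\lambda=1$. By Theorem \ref{thm:sing}, $p/W\to1$ uniformly on $D$. For the potential $Q_0$, the corresponding minimizer is $W$, whose squared norm is $A_m=\sqrt{2\pi/m}\,(1+O(1/m))$. Therefore
\[
A_m+\frac cm\le A_m+\int_D|p|^2\big(e^{-2mQ}-e^{-2mQ_0}\big)\dA\le\|p\|^2\le\|W\|^2\le A_m+\frac Cm.
\]
Since $\lambda(P_{m,m})=1/\|p\|$, we conclude that $(2\pi)^{-1/4}-m^{-1/4}\lambda(P_{m,m})\asymp m^{-1/2}$.
\end{proof}

\end{document}
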